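\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sz}{\mathcal{S}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\musc}{\mu_{\rm sc}}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title{A Killip--Simon sum rule on $\Z^d$ via Faddeev determinants}
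\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Killip--Simon sum rule from one dimension to the lattice $\Z^d$. The squared $\ell^2$ norm of a finitely supported potential is shown to be exactly the sum of three nonnegative spectral quantities: a Szeg\H{o} integral of minors of the scattering matrix, a sum over eigenvalues, and a sum over zeros of Faddeev determinants. The off-diagonal entries may also be perturbed. For square summable potentials, and for all Hilbert--Schmidt Jacobi perturbations on $\Z^2$, we deduce the quasi-Szeg\H{o} condition at every site. Under an a priori decay assumption the sum rule holds whether or not its sides are finite, and characterises square summable potentials by their scattering matrices. A finite-dimensional form of the argument shows that transport from most sites is ballistic up to the kinetic time, for every weak potential.
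\end{abstract}

\noindent\textbf{AMS classification numbers}\, Primary 47B36, Secondary 47A40, 81Q10, 81U20

\section{Introduction}

Let $d\ge2$. By a Jacobi operator on $\Z^d$ we mean a bounded selfadjoint operator on $\ell^2(\Z^d)$ of the form
\begin{equation}
(J\psi)(x)=\alpha_x\psi(x)+\frac1{2d}\sum_{|y-x|=1}b_{xy}\,\psi(y),
\end{equation}
where the $\alpha_x$ are real and each edge $\varepsilon=\{x,y\}$ carries a weight $b_\varepsilon=b_{xy}>0$. The free operator $\Delta$ has $\alpha\equiv0$, $b\equiv1$ and spectrum $[-1,1]$. We write $V$ for multiplication by $\alpha$, so that $b\equiv1$ gives the Schr\"odinger operator $\Delta+V$.

On the half line, perturbations of the free operator are governed by one analytic function in the unit disc $\D$, the perturbation determinant. Webb and Olver \cite{WO} realise it as the symbol of a connection coefficient matrix. Its zeros give the eigenvalues and its boundary modulus gives the spectral density. Killip and Simon \cite{KS} derived from it an identity between the entries of the operator and its spectral data in which every term is nonnegative, and this positivity is what makes Hilbert--Schmidt perturbations tractable.

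The conclusions of \cite{WO} name spectral multiplicity, and operators on $\Z^d$ in particular, as an obstacle to going further. Indeed, for $d\ge2$ the logarithm of the boundary modulus has no sign and no direct relation to the density. We show that positivity returns when the determinant is compared with a family of Faddeev determinants $D_a$, $0<a<1$, attached to the main diagonal of the lattice. Put
\[
n(\xi)=\frac1d\left(e^{i\xi_1}+\dots+e^{i\xi_d}\right).
\]
A free wave of momentum $\xi$ has energy $\re n(\xi)$, and its coordinate $\ell(x)=x_1+\dots+x_d$ advances with velocity $\im n(\xi)$.

\begin{definition}\label{def:tau}
Let $S(E)$ be the scattering matrix of $J$ at energy $E$, and let $S_v(E)$ be its compression to the momenta with $\im n(\xi)>v$. The \emph{transmission determinant} $\tau(E,v)\in[0,1]$ is the product of the singular values of $S_v(E)$. The \emph{Szeg\H{o} integral} of $J$ is
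\[
\Sz(J)=\frac2\pi\iint_{E^2+v^2<1,\ v>0}\log\frac1{\tau(E,v)}\,\d E\,\d v\in[0,\infty].
\]
\end{definition}

Let $E_k$ be the eigenvalues of $J$ outside $[-1,1]$, with multiplicity, and set
\[
F(E)=2\int_1^{|E|}\sqrt{s^2-1}\,\d s,\qquad \d\musc(E)=\frac2\pi\sqrt{1-E^2}\,\d E .
\]
Our main result concerns operators $J$ which differ from $\Delta$ in \emph{finitely many entries}.
\begin{itemize}
\item Theorem \ref{thm:sumrule}: If $Z(a)$ is the sum of $\log(1/|\zeta|)$ over the zeros $\zeta\in\D$ of $D_a$, then
\begin{equation}\label{eq:sumrule}
\Sz(J)+\sum_kF(E_k)+\int_0^1Z(a)\,2a\,\d a=\sum_x\alpha_x^2+\mathcal N(b).
\end{equation}
All five terms are nonnegative. The last depends only on $b$ and vanishes for Schr\"odinger operators.
\end{itemize}
Next let $J-\Delta$ be \emph{Hilbert--Schmidt}, with $b\equiv1$ if $d\ge3$.
\begin{itemize}
\item Theorem \ref{thm:HS}: The spectral density $w_x$ at every site $x$ satisfies the quasi-Szeg\H{o} condition $\int\log w_x\,\d\musc>-\infty$. Tridiagonalising $J$ from $x$ produces a Hilbert--Schmidt perturbation of the free Jacobi operator on the half line. The absolutely continuous part of $J$ is unitarily equivalent to $\Delta$.
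\end{itemize}
For \emph{Schr\"odinger operators} we also prove a converse and a dynamical counterpart.
\begin{itemize}
\item Theorem \ref{thm:converse}: Suppose that $\alpha\in\ell^p$ with $1\le p<d/3$, or that $d\ge3$ and $\alpha_x=\mathcal O(|x|^{-2s})$ with $s>1$. Then \eqref{eq:sumrule} holds in $[0,\infty]$, with $Z(a)$ defined by the inner factor of a regularised $D_a$, and
\[
\Sz(J)<\infty\quad\text{if and only if}\quad\sum_x\alpha_x^2<\infty .
\]
The hypothesis admits potentials outside $\ell^2$ when $d\ge5$, and admits all of $\ell^2$ when $d\ge7$.
\item Theorem \ref{thm:transport}: For any bounded potential of mean square $g^2$, the spreading from a site at time $t$ agrees with free spreading up to a relative error whose mean square over sites is at most $15d\,g^2|t|$.
\end{itemize}

\subsection{Relation to existing work on sum rules}

Deift and Killip \cite{DK} used a trace formula to show that $L^2$ potentials on the line preserve the absolutely continuous spectrum. Killip and Simon \cite{KS} found the positive sum rule and the resulting spectral characterisation. For $d=1$, equation \eqref{eq:sumrule} would be the whole-line form of their identity, with $\tau$ the modulus of the transmission coefficient and $Z=0$. We borrow from them the semicontinuity argument of Section \ref{sec:HS} and the step-by-step argument of Section \ref{sec:converse}.

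The sum rule was extended to finite blocks by Damanik, Killip and Simon \cite{DKS}, and recently to infinite blocks by Missaoui \cite{Mi}. Their free operator is a direct sum of copies of the scalar one, so all channels are open throughout the band. This excludes $\Z^d$, where channels close as the energy varies. Trace formulae on $\Z^d$ were obtained by Isozaki and Korotyaev \cite{IK} and by Korotyaev and Laptev \cite{KL}, but they contain an integral with no sign. We know of no earlier exact sum rule on $\Z^d$ with nonnegative scattering terms.

Directional Green's functions, and the link between their determinants and triangular factorisation of the scattering matrix, go back to Faddeev \cite{Fa}. Analytic principal minors play a similar part for first order systems \cite{BC}. Our observation is that, along the diagonal of $\Z^d$, the channels have nested spectra. Each $D_a$ is then analytic in a full disc, and the Jensen formulae for these discs add up to exactly the semicircle weight of Killip and Simon.

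\subsection{Relation to existing work on multidimensional operators}

Simon conjectured that $\int V^2(1+|x|)^{1-d}\,\d x<\infty$ preserves the absolutely continuous spectrum in $\R^d$. Szeg\H{o}-type conditions under additional hypotheses can be found in \cite{LNS} and the survey \cite{De}. The conjecture itself was recently disproved by Becker and Yang \cite{BY}. For unweighted $\ell^2$ potentials and $d\ge3$, Cook's method \cite{Co} gives wave operators and hence absolutely continuous spectrum. It gives no lower bound for the density, and it does not apply when $d=2$.

Weak \emph{random} potentials have been studied near the kinetic time $g^{-2}$ by Schlag, Shubin and Wolff \cite{SSW} and by Chen \cite{Ch}. Chen's Boltzmann limit shows that velocities do change on that scale. Theorem \ref{thm:transport} assumes no randomness. Its proof applies subharmonicity, in the manner of Herman \cite{Her}, to Henrici's departure from normality \cite{Hen}.

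\subsection{Outline of the paper}

\begin{itemize}
\item Section \ref{sec:scattering} collects standard facts and fixes the notation.
\item Section \ref{sec:faddeev} introduces the Faddeev determinants, and Section \ref{sec:finite} proves the sum rule.
\item Section \ref{sec:HS} treats Hilbert--Schmidt perturbations, and Section \ref{sec:converse} proves the converse.
\item Section \ref{sec:transport} concerns transport, and Section \ref{sec:conclusions} lists what remains open.
\end{itemize}

\section{Scattering theory on the lattice}\label{sec:scattering}

Let $\delta_x$ be the standard basis of $\ell^2(\Z^d)$, let $\mathbf e_j$ be the unit vectors of $\Z^d$, and let $U_j\delta_x=\delta_{x+\mathbf e_j}$. Orient each edge as $\varepsilon=(x_\varepsilon,y_\varepsilon)$ with $\ell(y_\varepsilon)=\ell(x_\varepsilon)+1$. Then
\[
J=\re N+V,\qquad N=\frac1d\sum_\varepsilon b_\varepsilon\,\delta_{y_\varepsilon}\langle\delta_{x_\varepsilon},\cdot\rangle,\qquad \Delta=\re N_0,\qquad N_0=\frac1d\sum_jU_j .
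\]
The matrix with \emph{symbol} $f\in L^1(\mathbb T^d)$ has $(x,y)$ entry $\int f(\xi)e^{i(y-x)\cdot\xi}\,\d\xi$, where $\d\xi$ has mass one. Thus $N_0$ has symbol $n$. The Joukowski map is $\lambda(\zeta)=\frac12(\zeta+\zeta^{-1})$. For $0<\theta<\pi$, the point $\lambda(\zeta)$ tends to $\cos\theta$ from the upper half plane as $\zeta\to e^{-i\theta}$ in $\D$.

\begin{lemma}[cf.\ \cite{KS}]\label{lem:PJ}
Let $J$ and $J'$ be bounded and selfadjoint, with $J-J'$ of finite rank and $\sigma(J')=[-1,1]$. Put $D(\zeta)=\det\big((J-z)(J'-z)^{-1}\big)$, where $z=\lambda(\zeta)$. Then $\log|D|$ is integrable on the unit circle and, as a function of $E=\cos\theta$, satisfies
\[
\int\log|D|\,\d\musc=\Tr(J^2-J'^2)-\sum_kF(E_k).
\]
\end{lemma}
\begin{proof}
The zeros of $D$ are the finitely many real points $\zeta_k$ with $\lambda(\zeta_k)=E_k$. Let $B$ be their Blaschke product, with $B(0)>0$. The function $D$ is a finite product of rank-one perturbation determinants, so it has bounded argument on each open half disc. The same is true of $B$. Hence $\log(D/B)=\sum c_j\zeta^j$ has bounded imaginary part and lies in $H^2$. On the circle $\musc$ becomes $(1-\cos2\theta)\,\d\theta/2\pi$, so the integral equals $c_0-c_2/2$. Finally,
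\begin{align*}
\log D&=-2\zeta\Tr(J-J')-2\zeta^2\Tr(J^2-J'^2)+\mathcal O(\zeta^3),\\
\log B&=\sum_k\Big(\log|\zeta_k|+\sum_{j\ge1}(\zeta_k^j-\zeta_k^{-j})\zeta^j/j\Big),
\end{align*}
and $F(\lambda(\zeta_k))=\log|\zeta_k|+\frac14(\zeta_k^{-2}-\zeta_k^2)$.
\end{proof}

With $\mathbf 1=(1,\dots,1)$ we have $n(\xi+\phi\mathbf 1)=e^{i\phi}n(\xi)$. Almost every $\xi$ therefore has a unique representation
\begin{equation}\label{eq:fibre}
\xi=\kappa+\phi\mathbf 1,\qquad \rho:=n(\kappa)\in(0,1],\qquad\text{and}\qquad \d\xi=\d\sigma(\kappa)\,\frac{\d\phi}{2\pi}
\end{equation}
for a probability measure $\sigma$. This exhibits $\Delta$ as a direct integral of one-dimensional operators with spectra $[-\rho,\rho]$. We have $\int\rho^2\,\d\sigma=1/d$. Also $\sigma\{\rho=a\}=0$ for each $a$, because $|n|^2$ is a nonconstant trigonometric polynomial.

The energy shell $\{\re n=E\}$ consists, up to a null set, of the points $\kappa\pm\arccos(E/\rho)\mathbf 1$ with $\rho>|E|$. Give each of the two branches the measure
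\begin{equation}\label{eq:shell}
\d m_E=\frac{\d\sigma(\kappa)}{2\pi\sqrt{\rho^2-E^2}},
\end{equation}
so that $\d\xi=\d m_E\,\d E$, and define $\Gamma\delta_x=e^{ix\cdot\xi}\in L^2(m_E)$. Let $R(z)=(\Delta-z)^{-1}$. For almost every $E$ the entries of $R^\pm=R(E\pm i0)$ exist, and $R^+-R^-=2\pi i\,\Gamma^*\Gamma$.

\emph{Until Theorem \ref{thm:HS}, the matrix $K=J-\Delta$ has finitely many nonzero entries.} All matrices are compressed to a finite set of sites which contains these entries and any other sites under discussion. We write $D(\zeta)=\det(1+KR(\lambda(\zeta)))$. By Lemma \ref{lem:PJ}, the matrices $1+KR^\pm$ are invertible for almost every $E$. The scattering matrix is the unitary operator \cite{Ya}
\begin{equation}\label{eq:S}
S(E)=1-2\pi i\,\Gamma(1+KR^+)^{-1}K\Gamma^* .
\end{equation}
Since $S-1$ has finite rank, $\tau=|\det S_v|$.

The boundary value of $(J-z)^{-1}$ is the symmetric matrix $G^+=R^+(1+KR^+)^{-1}$. The density of the matrix spectral measure of $J$ is the real symmetric matrix $W=\pi^{-1}\im G^+$. The identity
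\begin{equation}\label{eq:resid}
X(1+KX)^{-1}-Y(1+KY)^{-1}=(1+XK)^{-1}(X-Y)(1+KY)^{-1},
\end{equation}
applied to $R^+$ and $R^-$ in both orders, gives
\begin{equation}\label{eq:W}
W=\Phi_+^*\Phi_+=\Phi_-^*\Phi_-,\qquad \Phi_\pm=\Gamma(1+KR^\pm)^{-1}.
\end{equation}

\section{Faddeev determinants}\label{sec:faddeev}

Fix $0<a<1$. There is an absolute constant $c>0$ such that
\begin{equation}\label{eq:lower}
|\rho e^{i\phi}-a|\ge c\,(|\rho-a|+a|\phi|),\qquad|\phi|\le\pi .
\end{equation}
Since $\log\big||n|^2-a^2\big|$ is integrable, it follows that $|n-a|^{-1}\in L^1(\mathbb T^d)$.

\begin{definition}
For $\zeta\in\D$, let $X_a(\zeta)$ be the matrix with symbol $\big((n-a)+\zeta^2(\bar n-a)\big)^{-1}$. The \emph{Faddeev Green's function} and the \emph{Faddeev determinant} are
\[
R_a(\zeta)(x,y)=2\zeta^{1+\ell(x)-\ell(y)}X_a(\zeta)(x,y),\qquad D_a(\zeta)=\det\big(1+KR_a(\zeta)\big).
\]
\end{definition}

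The symbol is dominated by $(1-|\zeta|^2)^{-1}|n-a|^{-1}$. Hence the entries of $X_a$ are analytic in $\D$, and they are real for real $\zeta$. Conjugation by the diagonal matrix $\zeta^\ell$ gives
\begin{equation}\label{eq:Kzeta}
D_a(\zeta)=\det\big(1+K_\zeta X_a(\zeta)\big),\qquad K_\zeta=(N-N_0)+2\zeta V+\zeta^2(N-N_0)^*.
\end{equation}
So $D_a$ is analytic in $\D$, and $D_a(0)$ does not depend on $V$.

From now on
\[
E=a\cos\theta,\qquad v=a\sin\theta,\qquad 0<\theta<\pi,
\]
boundary values are radial limits at $e^{-i\theta}$, and $P_v$ is the projection in $L^2(m_E)$ onto $\{\im n>v\}$. Recall that the Smirnov class is an algebra which contains all bounded analytic functions and all analytic functions with positive real part.

\begin{lemma}\label{lem:Ra}
The entries of $X_a$ lie in the Smirnov class, and almost everywhere on the boundary
\begin{equation}\label{eq:Rabdry}
R_a=R^+-2\pi i\,\Gamma^*P_v\Gamma .
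\end{equation}
\end{lemma}
\begin{proof}
Let $\zeta$ be nonreal, $z=a\lambda(\zeta)$ and $k=\ell(x)-\ell(y)$. Using \eqref{eq:fibre} and substituting $u=e^{i\phi}/\zeta$, we obtain
\[
R_a(\zeta)(x,y)=\int e^{i(y-x)\cdot\kappa}\left(\frac1{2\pi i}\oint_{|u|=1/|\zeta|}\frac{u^{-k}}{\rho\lambda(u)-z}\,\frac{\d u}u\right)\d\sigma(\kappa).
\]
Define $\eta\in\D$ by $\rho\lambda(\eta)=z$. If the contour is replaced by the unit circle, the inner integral becomes $-2\eta^{|k|}/(\rho(\eta^{-1}-\eta))$ and the whole expression becomes $R(z)(x,y)$. The pole $1/\eta$ lies between the two contours precisely when $z/\rho=(a/\rho)\lambda(\zeta)$ is inside the ellipse $\{\lambda(u):|u|=|\zeta|\}$, that is, when $\rho>a$. Therefore
\begin{equation}\label{eq:Ra}
R_a(\zeta)(x,y)=R(z)(x,y)+\int_{\rho>a}e^{i(y-x)\cdot\kappa}\frac{2\eta^k}{\rho(\eta^{-1}-\eta)}\,\d\sigma(\kappa).
\end{equation}
As $z\to E+i0$ we have $\eta\to e^{-i\arccos(E/\rho)}$ uniformly in $\rho>a$. The integrand tends to $-ie^{i(y-x)\cdot\xi}/\sqrt{\rho^2-E^2}$, where $\xi=\kappa+\arccos(E/\rho)\mathbf 1$. At this point $\im n(\xi)=\sqrt{\rho^2-E^2}$, which exceeds $v$ exactly when $\rho>a$. By \eqref{eq:shell} this proves \eqref{eq:Rabdry}.

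The total contribution to \eqref{eq:Ra} of a channel with $\rho>a$ is $2(\eta^k-\eta^{|k|})/(\rho(\eta^{-1}-\eta))$, which is $\rho^{-1}$ times a polynomial in $z/\rho$. Thus $R_a(\zeta)(x,y)$ is a polynomial in $z$ plus the Cauchy transform of a finite complex measure on $[-a,a]$. Now
\[
\frac1{a\cos t-z}=-\frac{2\zeta}{a(1-\zeta^2)}\cdot\frac{1-\zeta^2}{1-2\zeta\cos t+\zeta^2},
\]
and the last factor has positive real part. So $X_a(\zeta)(x,y)$ times some power of $\zeta$ is in the Smirnov class. Since $X_a$ is analytic at $0$, the power can be removed.
\end{proof}

\begin{proposition}\label{prop:factor}
Let $G_a=R_a(1+KR_a)^{-1}$. Almost everywhere on the boundary,
\begin{equation}\label{eq:factor}
D_a=\det(1+KR^+)\,\det S_v(E).
\end{equation}
Wherever in addition $\tau(E,v)>0$,
\begin{equation}\label{eq:current}
G_a-G_a^T=W^{1/2}\,\Theta\,W^{1/2}\quad\text{with}\quad\|\Theta\|\le4\pi/\tau(E,v).
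\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:Rabdry},
\[
1+KR_a=(1+KR^+)\big(1-2\pi i\,(1+KR^+)^{-1}K\Gamma^*P_v\Gamma\big).
\]
Taking determinants and moving $P_v\Gamma$ to the front gives \eqref{eq:factor}.

Equations \eqref{eq:S} and \eqref{eq:Rabdry} also give $(1+R_aK)\Phi_-^*P_v=\Gamma^*P_vS_v$ on the range of $P_v$. Hence, by \eqref{eq:resid},
\[
G_a-G^+=-2\pi i\,(1+R_aK)^{-1}\Gamma^*P_v\Phi_+=-2\pi i\,\Phi_-^*P_vS_v^{-1}P_v\Phi_+ .
\]
All singular values of $S_v$ are at most one, so $\|S_v^{-1}\|\le1/\tau$. By \eqref{eq:W} and polar decomposition, $G_a-G^+=W^{1/2}\Theta_0W^{1/2}$ with $\|\Theta_0\|\le2\pi/\tau$. Now subtract the transpose, using that $G^+$ and $W^{1/2}$ are symmetric.
\end{proof}

The next lemma is needed only to express $Z(a)$ through zeros. A function is \emph{constructible} if it is a polynomial in globally subanalytic functions and logarithms of positive such functions. We use three facts.
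\begin{itemize}
\item If $f(x,y)$ is constructible and integrable in $y$ for every $x$, then $\int f(x,y)\,\d y$ is constructible \cite[Thm.~1.3]{CM}.
\item Constructible functions are definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}.
\item By Puiseux expansion, a constructible function of $t>0$ either vanishes near $0$ or is asymptotic there to $ct^\beta(\log t)^j$ with $c\ne0$.
\end{itemize}

\begin{lemma}\label{lem:blaschke}
If $D_a\not\equiv0$, then its inner factor is a finite Blaschke product.
\end{lemma}
\begin{proof}
The real and imaginary parts of $D_a$ are constructible functions on $\D$. The zero set is discrete and definable, hence finite. The set of boundary points at which $D_a$ has radial limit zero is null and definable, hence also finite. This set carries the singular measure of the inner factor. At an atom $\omega$ of that measure we would have $|D_a(r\omega)|\le e^{-c/(1-r)}$ as $r\to1$. This is impossible, since $|D_a(r\omega)|^2$ is a constructible function of $1-r$ with finitely many zeros.
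\end{proof}

\section{The sum rule for finitely supported perturbations}\label{sec:finite}

Define
\begin{equation}\label{eq:N}
\mathcal N(b)=\frac1{2d^2}\sum_\varepsilon(b_\varepsilon^2-1)-\int_0^1\log|D_a(0)|\,2a\,\d a .
\end{equation}
By \eqref{eq:lower}, $\int|n-a|^{-1}\d\xi$ is integrable against $a\,\d a$. Hence so is $\log^+|D_a(0)|$, and $\mathcal N(b)\in(-\infty,\infty]$. If $b\equiv1$ then $D_a(0)=1$ and $\mathcal N(b)=0$. Put $Z(a)=\sum\log(1/|\zeta|)$, summed with multiplicity over the zeros of $D_a$ in $\D$, with $Z(a)=\infty$ if $D_a(0)=0$.

\begin{theorem}\label{thm:sumrule}
Let $J$ be a Jacobi operator on $\Z^d$ which differs from $\Delta$ in finitely many entries. Then
\[
\Sz(J)+\sum_kF(E_k)+\int_0^1Z(a)\,2a\,\d a=\sum_x\alpha_x^2+\mathcal N(b),
\]
and every term is nonnegative.
\end{theorem}
\begin{proof}
If $D_a(0)=0$ on a set of positive measure then both sides are infinite, so suppose otherwise. Write $\langle f\rangle_a=\pi^{-1}\int_0^\pi f(a\cos\theta,a\sin\theta)\,\d\theta$ and
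\[
\mathcal L(a)=\big\langle\log|\det(1+KR^+)|\big\rangle_a .
\]
By Lemmas \ref{lem:Ra} and \ref{lem:blaschke}, the mean of $\log|D_a|$ over the unit circle is $\log|D_a(0)|+Z(a)$. The two half circles contribute equally. Thus \eqref{eq:factor} gives, for almost every $a$,
\begin{equation}\label{eq:jensen}
\mathcal L(a)-\log|D_a(0)|=\langle\log(1/\tau)\rangle_a+Z(a)\ge0 .
\end{equation}
Integrate against $2a\,\d a$. In polar coordinates $\int_0^1\langle f\rangle_a\,2a\,\d a$ is the mean of $f$ over the upper half disc. If $f$ depends only on $E$, this mean is $\int f\,\d\musc$. So the first term on the right integrates to $\Sz(J)$, while Lemma \ref{lem:PJ} gives
\begin{equation}\label{eq:Lint}
\int_0^1\mathcal L(a)\,2a\,\d a=\sum_x\alpha_x^2+\frac1{2d^2}\sum_\varepsilon(b_\varepsilon^2-1)-\sum_kF(E_k).
\end{equation}
This proves the identity. Its left side is nonnegative term by term, and taking $\alpha\equiv0$ shows that $\mathcal N(b)\ge0$.
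\end{proof}

\begin{example}[A single impurity]
Let $b\equiv1$ and let $\alpha$ be supported at the origin. By \eqref{eq:Ra},
\[
D_a(\zeta)=1-\alpha_0\int_{\rho<a}\frac{\d\sigma}{\sqrt{z^2-\rho^2}},\qquad z=a\lambda(\zeta),
\]
where the square root behaves like $z$ at infinity. This function has a zero in $\D$ exactly when $|\alpha_0|\int_{\rho<a}(a^2-\rho^2)^{-1/2}\,\d\sigma>1$. So the third term of the sum rule, which has no counterpart in one dimension, is positive for a strong impurity.
\end{example}

\section{Hilbert--Schmidt perturbations}\label{sec:HS}

We bound the spectral density from below by applying Jensen's inequality to minors of $G_a-G_a^T$. By \eqref{eq:current}, their boundary values are small wherever $W$ is small. Throughout this section \emph{either $b\equiv1$ or $d=2$}, and
\[
\mathcal P(J)=\sum_x\alpha_x^2+\frac1{2d^2}\sum_\varepsilon\big(b_\varepsilon^2-1-\log b_\varepsilon^2\big).
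\]

\subsection{Estimates at the centre of the disc}

Define a matrix indexed by edges,
\[
\K(\varepsilon,\varepsilon')=d^{-1}X_a(0)(x_\varepsilon,y_{\varepsilon'}).
\]
Put $\pi_a=\sigma\{\rho>a\}$. Symmetry in the coordinates and \eqref{eq:fibre} give
\begin{equation}\label{eq:pia}
\K(\varepsilon,\varepsilon)=\frac1d\int\frac n{n-a}\,\d\xi=\frac{\pi_a}d,\qquad\int_0^1\pi_a\,2a\,\d a=\int\rho^2\,\d\sigma=\frac1d .
\end{equation}
By \eqref{eq:Kzeta}, $D_a(0)=\det(1+(b-1)\K)$, where $b$ is read as a diagonal matrix. For a set $A$ of $m$ edges, let $\K_A$ be the corresponding principal submatrix and let $\partial_A=\prod_{\varepsilon\in A}\partial/\partial b_\varepsilon$. When $D_a(0)\ne0$, differentiating the determinant gives
\begin{equation}\label{eq:minor}
\partial_AD_a(0)=D_a(0)\det\big[\K(1+(b-1)\K)^{-1}\big]_A .
\end{equation}

For $d=2$ these quantities are expectations. Form the honeycomb graph with a black and a white copy of $\Z^2$. Join black $x$ to white $x$ with weight $a$, and to white $x+\mathbf e_1$ and $x+\mathbf e_2$ with weight $\frac12$. Its Kasteleyn matrix is $N_0+a$, and the weights satisfy the strict triangle inequalities.

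Kenyon's theorem \cite{Ke}, \cite[\S4]{KOS} provides a random perfect matching of this graph in which a finite set of edges occurs with probability equal to the product of their weights times the corresponding minor of the matrix with symbol $(n+a)^{-1}$. Replacing this symbol by $(n-a)^{-1}$ multiplies the $(x_\varepsilon,y_{\varepsilon'})$ entry by $(-1)^{\ell(x_\varepsilon)-\ell(x_{\varepsilon'})}$, which does not affect those minors. So there is a random set $\mathcal X$ of edges of $\Z^2$ with
\begin{equation}\label{eq:kenyon}
\mathbb P(A\subset\mathcal X)=\det\K_A\qquad\text{for every finite }A .
\end{equation}

\begin{lemma}\label{lem:centre}
Put $\beta(a)=d^{-1}\pi_a\sum_\varepsilon\log b_\varepsilon$. Then $D_a(0)\ge e^{\beta(a)}$. If $\K_A$ is invertible, then
\[
\log|\partial_AD_a(0)|\ge\beta(a)-\gamma_A(a),\qquad\gamma_A(a)=-\log|\det\K_A|+C_m\,a^{-3/2}\,\|\K_A^{-1}\|\,\|\log b\|_{\ell^2}.
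\]
\end{lemma}
\begin{proof}
This is immediate if $b\equiv1$, so let $d=2$. Expanding in principal minors and using \eqref{eq:kenyon}, we find $D_a(0)=\mathbb E\prod_{\varepsilon\in\mathcal X}b_\varepsilon$. The first claim follows from convexity of the exponential. In the same way,
\[
\partial_AD_a(0)=\det\K_A\cdot\mathbb E\Big[\prod_{\varepsilon\in\mathcal X\setminus A}b_\varepsilon\ \Big|\ A\subset\mathcal X\Big]\ge\det\K_A\cdot\exp\sum_\varepsilon p_\varepsilon\log b_\varepsilon,
\]
where $p_\varepsilon=\mathbb P(\varepsilon\in\mathcal X\setminus A\mid A\subset\mathcal X)$. By \eqref{eq:kenyon} and the Schur complement formula,
\[
p_\varepsilon=\K(\varepsilon,\varepsilon)-\K(\varepsilon,A)\,\K_A^{-1}\,\K(A,\varepsilon),
\]
both sides being zero for $\varepsilon\in A$. By the Hausdorff--Young inequality, the $\ell^2$ norm in $\varepsilon$ of the last term is at most $C_m\|\K_A^{-1}\|\,\|(n-a)^{-1}\|_{L^{4/3}}^2$. For $d=2$ the variable $\rho$ has density $\frac2\pi(1-\rho^2)^{-1/2}$. Hence \eqref{eq:lower} gives
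\[
\int|n-a|^{-4/3}\,\d\xi\le\frac Ca\int_0^1\frac{\d\rho}{|\rho-a|^{1/3}\sqrt{1-\rho^2}}\le\frac{C'}a .
\]
The second claim now follows from the Cauchy--Schwarz inequality.
\end{proof}

By \eqref{eq:N} and \eqref{eq:pia}, the first claim shows that the right side of the sum rule is at most $\mathcal P(J)$.

\subsection{The quasi-Szeg\H{o} condition}

For an interval $I=(a_1,a_2)\subset(0,1)$, put
\[
\omega_I(E)=\frac2\pi\Big(\sqrt{(a_2^2-E^2)_+}-\sqrt{(a_1^2-E^2)_+}\Big).
\]
This weight is continuous, and positive on $(-a_2,a_2)$. If $f$ depends only on $E$, then $\int_I\langle f\rangle_a\,2a\,\d a=\int f\omega_I\,\d E$.

\begin{proposition}\label{prop:szego}
Let $x_1,\dots,x_m$ be distinct sites with the same value of $\ell$, and let $W_{\mathbf x}=[W(x_i,x_j)]$. Suppose that either $m=1$ and $I=(0,1)$, or $\bar I\subset(1-1/d,1)$. Then
\[
\int\log\det W_{\mathbf x}\ \omega_I\,\d E\ge-2m\,\mathcal P(J)-C\,(1+\|\log b\|_{\ell^2}),
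\]
where $C$ depends only on $d$, $I$ and the differences $x_i-x_j$.
\end{proposition}
\begin{proof}
Put $y_i=x_i+\mathbf e_1$ and let $A$ consist of the edges $(x_i,y_i)$. We first check that
\begin{equation}\label{eq:gamma}
\int_I\gamma_A(a)\,2a\,\d a\le C\,(1+\|\log b\|_{\ell^2}).
\end{equation}
If $m=1$ then $\K_A=\pi_a/d$. Since $1-|n(\xi)|$ vanishes quadratically on the diagonal of $\mathbb T^d$, we have $\pi_a\ge c(1-a)^{(d-1)/2}$. This gives \eqref{eq:gamma}, because the second term of $\gamma_A$ is present only for $d=2$.

In the other case, \eqref{eq:fibre} gives
\[
\K_A(i,j)=\frac1d\int_{\rho>a}e^{i(x_j-x_i)\cdot\kappa}\,\frac{e^{i\kappa_1}}\rho\,\d\sigma(\kappa).
\]
On the domain of integration $\cos\kappa_1\ge d\rho-(d-1)>0$. A nonzero trigonometric polynomial cannot vanish almost everywhere on the open set $\{|n|>a\}$. So the Hermitian part of $\K_A$ is positive definite, and it decreases with $a$. Hence $\|\K_A^{-1}\|$ is bounded on $I$, and \eqref{eq:gamma} holds again.

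Now consider
\[
f_a(\zeta)=D_a(\zeta)^m\det\big[G_a(x_i,y_j)-G_a(y_j,x_i)\big]_{i,j=1}^m .
\]
With $Y=X_a(1+K_\zeta X_a)^{-1}$, the matrix entries here are $2Y(x_i,y_j)-2\zeta^2Y(y_j,x_i)$. By Cramer's rule and Lemma \ref{lem:Ra}, $f_a$ is in the Smirnov class, and it is real for real $\zeta$. At $\zeta=0$ the matrix $[d^{-1}Y(x_\varepsilon,y_{\varepsilon'})]$ equals $\K(1+(b-1)\K)^{-1}$. So \eqref{eq:minor} and Lemma \ref{lem:centre} give
\[
\log|f_a(0)|=\log\big|(2d)^mD_a(0)^{m-1}\partial_AD_a(0)\big|\ge m\beta(a)-\gamma_A(a).
\]
Since $D_a(0)\neq0$, equation \eqref{eq:factor} shows that $\tau>0$ almost everywhere. The powers of $\tau$ coming from \eqref{eq:factor} and \eqref{eq:current} cancel, so on the boundary
\[
|f_a|\le(4\pi)^m\,|\det(1+KR^+)|^m\,(\det W_{\mathbf x}\det W_{\mathbf y})^{1/2}.
\]
Jensen's inequality for $f_a$ therefore yields, for $a\in I$,
\[
m\big(\mathcal L(a)-\beta(a)\big)+\tfrac12\big\langle\log(\det W_{\mathbf x}\det W_{\mathbf y})\big\rangle_a\ge-\gamma_A(a)-m\log4\pi .
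\]
Integrate over $I$ against $2a\,\d a$. By \eqref{eq:jensen} and Lemma \ref{lem:centre}, $\mathcal L-\beta\ge0$ almost everywhere on $(0,1)$. By \eqref{eq:Lint} and \eqref{eq:pia}, its integral over $(0,1)$ is at most $\mathcal P(J)$. It remains to use \eqref{eq:gamma} and
\[
\int\log\det W_{\mathbf y}\ \omega_I\,\d E\le\int\Tr W_{\mathbf y}\ \omega_I\,\d E\le m .\qedhere
\]
\end{proof}

\begin{lemma}[cf.\ \cite{KS,DKS}]\label{lem:usc}
Let $\mu_L\to\mu$ be weakly convergent positive $m\times m$ matrix measures on a compact interval, whose absolutely continuous parts have densities $W_L$ and $W$. If $\omega\ge0$ is continuous, then
\[
\int\log\det W\ \omega\,\d E\ge\limsup_{L\to\infty}\int\log\det W_L\ \omega\,\d E .
\]
\end{lemma}
\begin{proof}
For positive definite $Y$ we have $\log\det W_L\le\Tr(YW_L)-\log\det Y-m$. If $Y(E)$ is continuous with $1/k\le Y\le k$, the upper limit is therefore at most
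\[
\int\omega\Tr(Y\d\mu)-\int(\log\det Y+m)\,\omega\,\d E .
\]
By Lusin's theorem the same holds for Borel $Y$ with these bounds. Take $Y=1/k$ on a null set carrying the singular part of $\mu$. Elsewhere take $Y=W^{-1}$ with its eigenvalues clipped to $[1/k,k]$. Then let $k\to\infty$ and use monotone convergence.
\end{proof}

We also need the theorem of Killip and Simon \cite[Thm.~1]{KS}. A probability measure with absolutely continuous density $w$ is the spectral measure of a Hilbert--Schmidt perturbation of the free half-line Jacobi operator if and only if its essential support is $[-1,1]$, its atoms $E_k$ outside $[-1,1]$ satisfy $\sum(|E_k|-1)^{3/2}<\infty$, and $\int\log w\,\d\musc>-\infty$.

\begin{theorem}\label{thm:HS}
Let $J$ be a Jacobi operator on $\Z^d$ with $\sum\alpha_x^2+\sum(b_\varepsilon-1)^2<\infty$, and suppose that $b\equiv1$ or $d=2$. Let $\mu_x$ be the spectral measure of $\delta_x$, with absolutely continuous density $w_x$. Then the following hold.
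\begin{enumerate}[(i)]
\item $\sum_kF(E_k)\le\mathcal P(J)<\infty$.
\item For every $x$, $\ \int\log w_x\,\d\musc\ge-2\mathcal P(J)-C_d(1+\|\log b\|_{\ell^2})$.
\item For every $x$, the half-line Jacobi operator with spectral measure $\mu_x$ is a Hilbert--Schmidt perturbation of the free one.
\item The absolutely continuous part of $J$ is unitarily equivalent to $\Delta$.
\end{enumerate}
\end{theorem}
\begin{proof}
The weights are positive and tend to one, so $\mathcal P(J)$ and $\|\log b\|_{\ell^2}$ are finite. Let $J_L$ agree with $J$ in the box of radius $L$ and with $\Delta$ outside it. Then $J_L\to J$ in norm, and truncation increases neither $\mathcal P$ nor $\|\log b\|_{\ell^2}$.

Part (i) holds for $J_L$ by Theorem \ref{thm:sumrule} and Lemma \ref{lem:centre}. It passes to the limit by the min-max principle and Fatou's lemma. By Lemma \ref{lem:usc}, Proposition \ref{prop:szego} also passes to the limit. Its first case is (ii). Part (iii) follows from (i), (ii), Weyl's theorem and the theorem of Killip and Simon.

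The second case of the proposition shows that $\det W_{\mathbf x}>0$ almost everywhere on $(-a_2,a_2)$, for every $m$ and for $a_2$ arbitrarily close to $1$. So the absolutely continuous part of $J$ has infinite multiplicity almost everywhere on $[-1,1]$, and it has no spectrum elsewhere. The same is true of $\Delta$, which gives (iv).
\end{proof}

\section{A converse for decaying potentials}\label{sec:converse}

In this section $J=\Delta+V$, and
\begin{equation}\label{eq:class}
\alpha\in\ell^p\text{ for some }1\le p<d/3,\qquad\text{or}\qquad d\ge3\text{ and }\alpha_x=\mathcal O(|x|^{-2s})\text{ for some }s>1 .
\end{equation}
Write $V=u\Sigma u$ with $u=|V|^{1/2}$ and $\Sigma=\operatorname{sgn}V$, and put
\[
B(z)=uR(z)u,\qquad B_a(\zeta)=2\zeta\,uX_a(\zeta)u .
\]
Let $\chi_L$ be the indicator function of $\{|x|>L\}$, and let $\mathfrak S_q$ denote the Schatten class.

\begin{lemma}\label{lem:uniform}
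For some integer $q$, the operators $B(z)$ and $B_a(\zeta)$ are bounded in $\mathfrak S_q$ uniformly in $z\notin[-1,1]$, $a$ and $\zeta$, and have boundary values in $\mathfrak S_q$. Moreover $\|\chi_LB\|$ and $\|\chi_LB_a\|$ tend to zero uniformly as $L\to\infty$.
\end{lemma}
\begin{proof}
For $w\in\C$, the entries of the unitary operator $T_w=\exp(i\re(\bar wN_0))$ have modulus $\prod_j|\mathrm J_{x_j-y_j}(|w|/d)|$. The Bessel functions obey $|\mathrm J_k(t)|\le C(1+t)^{-1/3}$ for all $k$, and $|\mathrm J_k(t)|\le C(1+t)^{-1/2}$ for $|k|\le t/2$. We claim that there are $q$ and $\nu>1$ such that
\begin{equation}\label{eq:decay}
\|uT_wu\|_{\mathfrak S_q}\le C(1+|w|)^{-\nu},
\end{equation}
and that this remains true if one factor $u$ is translated by a lattice step.

In the first case of \eqref{eq:class}, interpolate between the operator norm for weights in $\ell^\infty$ and the Hilbert--Schmidt norm for weights in $\ell^2$. This gives $\nu=d/3p$ for any $q\ge2p$.

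In the second case, first take the weight $(1+|x|)^{-s_0}$ with $s_0>d/2$ and split it at $|x|=|w|/4d$. This gives an operator norm $\mathcal O(|w|^{-d/2})$. Now take $1<s_1<\min(s,d/2)$. Interpolation gives the exponent $\nu=ds_1/2s_0$ for the weight $(1+|x|)^{-s_1}$, and $\nu>1$ if $s_0$ is close to $d/2$. The remaining factor $(1+|x|)^{s_1-s}$ lies in $\mathfrak S_q$ for large $q$. This proves the claim.

The assertions about boundedness and boundary values of $B$ follow from $R(z)=i\int_0^\infty e^{itz}T_{-t}\,\d t$ for $\im z>0$, and from taking adjoints. For $B_a$, let $\zeta=re^{i\theta}$, $c=(1-r^2)/(1+r^2)$ and $h=e^{-i\theta}(n-a)$. The symbol of $2\zeta X_a$ is $\frac{2r}{1+r^2}(\re h+ic\im h)^{-1}$. Fourier inversion in the plane gives
\[
B_a(\zeta)=\frac{r}{\pi i(1+r^2)}\iint\frac{\Psi(t,y)}{ct+iy}\,\d t\,\d y,
\]
where $\Psi(t,y)$ is the operator with symbol $e^{i(t\re h+y\im h)}$, multiplied by $u$ on both sides. To justify this entrywise, insert a Gaussian factor. The resulting symbols are dominated by $C_c|h|^{-1}\in L^1$, so the factor can be removed again.

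By \eqref{eq:decay}, $\Psi$ and $\partial_y\Psi$ are $\mathcal O((1+|t|+|y|)^{-\nu})$ in $\mathfrak S_q$. For $|y|\ge1$ use $|ct+iy|\ge|y|$. For $|y|<1$ subtract $\Psi(t,0)$ and use $\big|\int_{-1}^1(ct+iy)^{-1}\d y\big|\le\pi$. These bounds do not depend on $c$, and dominated convergence gives the limit as $r\to1$.

The last assertion follows by applying the uniform bounds to a larger weight $\tilde u$ of the same kind, chosen so that $u/\tilde u\to0$ at infinity.
\end{proof}

In particular $\Gamma u$ is compact for almost every $E$, since $2\pi i(\Gamma u)^*\Gamma u=B-B^*$ with $B=B(E+i0)$. Formula \eqref{eq:S} takes its usual form
\[
S(E)=1-2\pi i\,\Gamma u\,(1+\Sigma B)^{-1}\Sigma\,(\Gamma u)^* .
\]
The regularised determinant $\det_q(1+\Sigma B_a(\zeta))$ is bounded and analytic in $\D$, and equals one at the origin. Let $I_a$ be its inner factor, and put $Z(a)=-\log|I_a(0)|$. For finitely supported $V$ this agrees with Section \ref{sec:finite}.

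\begin{theorem}\label{thm:converse}
Let $J=\Delta+V$, where $V$ satisfies \eqref{eq:class}. Then
\[
\Sz(J)+\sum_kF(E_k)+\int_0^1Z(a)\,2a\,\d a=\sum_x\alpha_x^2\qquad\text{in }[0,\infty],
\]
and the second and third terms are finite. Consequently $\alpha\in\ell^2$ if and only if $\Sz(J)<\infty$.
\end{theorem}
\begin{proof}
Take $L$ so large that $\|\chi_LB\|\le\frac14$ and $\|\chi_LB_a\|\le\frac14$. A prime will refer to the tail $V'=\chi_LV$, so that $\Sigma'=\chi_L\Sigma$ and $J'=\Delta+V'$. Then $J'$ has no eigenvalues outside $[-1,1]$, and $\|S'(E)-1\|\le\frac23$. Since $\Sigma-\Sigma'$ has finite rank, we may define
\[
\widetilde D=\det\big((1+\Sigma B)(1+\Sigma'B)^{-1}\big),\qquad\widetilde D_a=\det\big((1+\Sigma B_a)(1+\Sigma'B_a)^{-1}\big).
\]
The first is the perturbation determinant of the pair $J$, $J'$. So $J$ has finitely many eigenvalues outside $[-1,1]$, and Lemma \ref{lem:PJ} gives
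\begin{equation}\label{eq:step1}
\int\log|\widetilde D|\,\d\musc=\sum_{|x|\le L}\alpha_x^2-\sum_kF(E_k).
\end{equation}
The second is bounded uniformly in $a$ and $\zeta$, and $\widetilde D_a(0)=1$. Furthermore,
\[
{\det}_q(1+\Sigma B_a)=\widetilde D_a\cdot{\det}_q(1+\Sigma'B_a)\cdot\exp\sum_{j=1}^{q-1}\frac{(-1)^j}j\Tr\big((\Sigma B_a)^j-(\Sigma'B_a)^j\big).
\]
The last two factors have bounded logarithms, so $\widetilde D_a$ has inner factor $I_a$. Hence
\begin{equation}\label{eq:step2}
\langle\log|\widetilde D_a|\rangle_a=Z(a),
\end{equation}
and $Z$ is bounded.

Truncate $V$ and $V'$ to $|x|\le M$, apply \eqref{eq:factor} to both, and divide. By the resolvent identity, each of the three quotients is a determinant $\det(1+Y_M)$ with $Y_M$ of rank at most $\#\{|x|\le L\}$. For almost every $E$ these operators converge in norm as $M\to\infty$. Therefore $\widetilde D_a=\widetilde D\det\big(S_v(S_v')^{-1}\big)$ almost everywhere.

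Multiplying $S_v'$ by an operator $1+Y$, with $Y$ of finite rank, multiplies the product of its singular values by $|\det(1+Y)|$. So $\tau\,|\widetilde D|=\tau'\,|\widetilde D_a|$. Take logarithms and integrate, using \eqref{eq:step1} and \eqref{eq:step2}:
\begin{equation}\label{eq:step}
\Sz(J)+\sum_kF(E_k)+\int_0^1Z(a)\,2a\,\d a=\sum_{|x|\le L}\alpha_x^2+\Sz(J').
\end{equation}
The product of the singular values of a contraction is upper semicontinuous under norm convergence. Applying Theorem \ref{thm:sumrule} to the truncations of $V'$ and using Fatou's lemma, we obtain
\[
0\le\Sz(J')\le\sum_{|x|>L}\alpha_x^2 .
\]
Thus the left side of \eqref{eq:step} lies between $\sum_{|x|\le L}\alpha_x^2$ and $\sum_x\alpha_x^2$ for all large $L$.
\end{proof}

\section{Transport up to the kinetic time}\label{sec:transport}

The sum rule limits how much a potential can change the velocity of a wave. A similar limit holds at finite times. In this section $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For a matrix $Y$ with eigenvalues $\mu_i$, the departure from normality is defined by $\dep(Y)^2=\|Y\|_2^2-\sum|\mu_i|^2$.

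\begin{lemma}\label{lem:dep}
Let $N$ be a normal matrix, let $V$ be a Hermitian matrix of the same size, and let $0<s<1$. Put $Y_\theta=\re(e^{-i\theta}N)+V+is\im(e^{-i\theta}N)$. Then
\[
\frac1{2\pi}\int_0^{2\pi}\dep(Y_\theta)^2\,\d\theta\le\frac{2s}{1+s}\,\|V\|_2^2 .
\]
\end{lemma}
\begin{proof}
Define $r\in(0,1)$ by $s=(1-r^2)/(1+r^2)$. Let $\mu_i(\zeta)$ be the eigenvalues of $M(\zeta)=N+(r+r^{-1})\zeta V+\zeta^2N^*$, and put
\[
\varphi(\zeta)=\sum_i\frac{|\mu_i|^2-\re(\bar\zeta^2\mu_i^2)}{1-|\zeta|^4}=\sum_i\max_{w\in\C}\Big(\re(2w\mu_i-\zeta^2w^2)-|w|^2\Big).
\]
Away from finitely many points the $\mu_i$ can be chosen locally analytic, so each summand is a maximum of harmonic functions. Since $\varphi$ is continuous, it is subharmonic in $\D$. Normality gives $\varphi(0)=\|N\|_2^2$.

We have $M(re^{i\theta})=(1+r^2)e^{i\theta}Y_\theta$, and so
\[
s\,\varphi(re^{i\theta})=(1-r^2)\|\re Y_\theta\|_2^2+(1+r^2)\|\im Y_\theta\|_2^2-\dep(Y_\theta)^2 .
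\]
The two squared norms have means $\frac12\|N\|_2^2+\|V\|_2^2$ and $\frac12s^2\|N\|_2^2$. Thus the first two terms together have mean $s\|N\|_2^2+(1-r^2)\|V\|_2^2$. The result follows from the sub-mean value inequality and $1-r^2=2s/(1+s)$.
\end{proof}

For $J=\Delta+V$, the velocity operators are $\mathsf v_j=i[J,x_j]=d^{-1}\im U_j$. The spreading from a site $x$ is measured by
\[
\varrho_x(t)^2=\sum_y|y-x|^2\,|\langle\delta_y,e^{-itJ}\delta_x\rangle|^2 .
\]
For $V=0$ one has $\varrho_x(t)=\varrho_{\rm free}(t)=|t|/\sqrt{2d}$. Let $\Lambda_L=[-L,L]^d\cap\Z^d$.

\begin{theorem}\label{thm:transport}
Let $J=\Delta+V$. If $\alpha\in\ell^2$, then for all $t$,
\begin{equation}\label{eq:golden}
\sum_{j=1}^d\big\|e^{itJ}\mathsf v_je^{-itJ}-\mathsf v_j\big\|_2^2\le16\,|t|\sum_x\alpha_x^2 .
\end{equation}
If $\alpha$ is any bounded potential and $g^2=\limsup_{L\to\infty}|\Lambda_L|^{-1}\sum_{x\in\Lambda_L}\alpha_x^2$, then for all $t\ne0$,
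\begin{equation}\label{eq:ballistic}
\limsup_{L\to\infty}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\left(\frac{\varrho_x(t)}{\varrho_{\rm free}(t)}-1\right)^2\le15\,d\,g^2|t| .
\end{equation}
\end{theorem}
\begin{proof}
Let $\mathsf v=\sum_j\mathsf v_j=\im N_0$. We first show that
\begin{equation}\label{eq:comm}
\|[e^{itJ},\mathsf v]\|_2\le4|t|^{1/2}\|V\|_2 .
\end{equation}
For $|t|\le1$ the left side is at most $|t|\,\|[V,\mathsf v]\|_2\le2|t|\,\|V\|_2$. So let $|t|>1$ and $s=1/|t|$. By Fatou's lemma we may take $V$ finitely supported.

Apply Lemma \ref{lem:dep} to $N_0$ and $V$ on the torus $(\Z/L\Z)^d$, with $L$ large. Conjugation by $e^{2\pi i\ell/L}$ shows that $\dep(Y_\theta)$ has period $2\pi/L$. Hence there is $\theta\in[0,2\pi/L]$ with $\dep(Y_\theta)^2\le2s\|V\|_2^2$. Write $Y_\theta=\hat J+is\hat{\mathsf v}$ with $\hat J$ and $\hat{\mathsf v}$ Hermitian.

Pass to an orthonormal basis in which $Y_\theta$ is triangular. The off-diagonal parts of $\hat J$ and $s\hat{\mathsf v}$ each have Hilbert--Schmidt norm $\dep(Y_\theta)/\sqrt2\le s^{1/2}\|V\|_2$. The diagonal part $Q$ of $\hat{\mathsf v}$ has $\|Q\|\le1$ and commutes with the diagonal part of $\hat J$. Therefore
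\[
\|[e^{it\hat J},\hat{\mathsf v}]\|_2\le2\|\hat{\mathsf v}-Q\|_2+|t|\,\|[\hat J,Q]\|_2\le2\big(s^{-1/2}+|t|s^{1/2}\big)\|V\|_2=4|t|^{1/2}\|V\|_2 .
\]
As $L\to\infty$, each entry of this commutator converges to the corresponding entry of $[e^{itJ},\mathsf v]$. Fatou's lemma gives \eqref{eq:comm}. By reflecting coordinates, \eqref{eq:comm} holds for every sum $\sum_j\pm\mathsf v_j$. Squaring and averaging over the signs gives \eqref{eq:golden}.

Next, $\varrho_x(t)^2=\sum_j\big\|\int_0^te^{it'J}\mathsf v_je^{-it'J}\delta_x\,\d t'\big\|^2$. So \eqref{eq:golden} and Minkowski's inequality give
\[
\sum_x\big(\varrho_x(t)-\varrho_{\rm free}(t)\big)^2\le\tfrac{64}9\,|t|^3\sum_x\alpha_x^2 .
\]
For bounded $\alpha$, apply this to its restriction to $\Lambda_L$. By the power series for $e^{-itJ}$, the restriction changes $\varrho_x(t)$ by a bounded amount which tends to zero, uniformly in $L$, as the distance from $x$ to the complement of $\Lambda_L$ grows. Dividing by $|\Lambda_L|\,\varrho_{\rm free}(t)^2$ and using $128/9<15$ gives \eqref{eq:ballistic}.
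\end{proof}

\section{Conclusions}\label{sec:conclusions}

The Killip--Simon sum rule has an exact analogue on $\Z^d$ in every dimension. Variable multiplicity enters in two ways. The transmission coefficient becomes a function of velocity as well as energy, and the zeros of the Faddeev determinants contribute a further nonnegative term.

Three limitations remain. First, our converse needs the a priori condition \eqref{eq:class}, whereas the half-line theorem needs none. We do not know whether it holds for all short-range potentials. Second, for $d\le6$ we have proved the consequences in Theorem \ref{thm:HS} for every square summable potential, but not the identity itself. For $d=2$ this would require a definition of $\tau$ which does not rely on ordinary wave operators. Third, for $d\ge3$ we have no bound for $\mathcal N(b)$ in terms of $\sum(b_\varepsilon^2-1-\log b_\varepsilon^2)$, because the matching argument is planar.

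It is also natural to ask about other periodic operators. Their channels need not have nested spectra in any direction, so the Faddeev determinants may jump across curves in the complex plane. Whether these jumps can be arranged into a nonnegative term is open.

\end{document}
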